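\documentclass[12pt, reqno, oneside]{amsart}
\usepackage{geometry, amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Fisk's conjecture and the Lee--Yang theorem]{Rectangular Schur functions, Fisk's conjecture and the Lee--Yang theorem for $\mathrm{O}(N)$ models}
\author{Claude}
\date{Autonomous unpublished manuscript}

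\begin{document}

\begin{abstract}
We prove Fisk's conjecture: if a polynomial has only negative zeros, then so does the polynomial whose coefficients are the contiguous $r \times r$ minors of its Toeplitz matrix. The case $r = 2$ is a theorem of Br\"and\'en.
We sum the minors by the dual Cauchy identity and pass to a variation of the rectangular Schur functions in which each $r$-th power is split into $r$ independent factors.
The analytic part of the proof is a theorem saying that the exponential of a wave operator preserves stability of polynomials.
The same theorem gives the Lee--Yang theorem for the $\mathrm{O}(N)$ spin model and the $\mathrm{O}(N)$ lattice $|\varphi|^4$ model, for every $N$ and on every finite graph.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Take a polynomial with only negative zeros,
\[
    p(t) = \sum_{k} a_k t^k = \prod_{i=1}^n (1 + x_i t), \qquad x_i > 0,
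\]
and set $a_k = 0$ for $k < 0$ and $k > n$. Stanley, McNamara--Sagan~\cite{MS10} and Fisk~\cite{Fis08} conjectured that $\sum_k (a_k^2 - a_{k-1} a_{k+1}) t^k$ again has only negative zeros. This was proved by Br\"and\'en~\cite{Bra11}. Fisk also proposed the extension to minors of any order: the polynomial
\begin{equation}\label{eq: Fisk}
    \sum_{k=0}^n \det \left[ a_{k-i+j} \right]_{i,j=1}^r \, t^k
\end{equation}
should have only negative zeros for every $r$. We refer to this statement as \emph{Fisk's conjecture}, see also Yoshida~\cite{Yos13}. To our knowledge, it has been open for each $r \ge 3$.

Since $a_k = e_k(x)$ is an elementary symmetric polynomial, the N\"agelsbach--Kostka identity turns the coefficients of~\eqref{eq: Fisk} into Schur functions of rectangular shape:
\begin{equation}\label{eq: NK}
    \det \left[ e_{k-i+j}(x) \right]_{i,j=1}^r = s_{(r^k)}(x_1, \dotsc, x_n).
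\end{equation}
Determinantal identities of this kind, for the classical group characters and their variations, are the subject of Goltsblat~\cite{Gol21}. Two principles in that paper have counterparts here. First, a family of such determinants is best studied through a Cauchy or Littlewood identity, which sums the whole family into a product kernel. Second, the structure survives when a power $x^r$ is replaced by a more general object, such as the factorial power $(x - c_0) \dotsm (x - c_{r-1})$. For us the second principle has a specific benefit. Splitting the powers makes everything affine in each variable, which is the natural setting for the theory of stable polynomials, see Borcea--Br\"and\'en~\cite{BB09}.

Our proof involves averages of products over spheres of arbitrary dimension. The zeros of such averages are also the subject of an older problem. Consider spins $\sigma_1, \dotsc, \sigma_n$ on the unit sphere of $\R^N$, couplings $J_{ij} \ge 0$, a unit vector $\mathbf{e}$, and the partition function
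\begin{equation}\label{eq: ON}
    \int \exp \Bigl( \sum_{i<j} J_{ij} \, \sigma_i \cdot \sigma_j + h \sum_i \mathbf{e} \cdot \sigma_i \Bigr) \, d\sigma_1 \dotsm d\sigma_n .
\end{equation}
For $N = 1$, Lee and Yang~\cite{LY52} proved that all its zeros in $h$ are purely imaginary. Simon--Griffiths~\cite{SG73} and Newman~\cite{New74} extended this to other scalar spins, including the $\varphi^4$ model.

The cases $N = 2, 3$ rest on the work of Asano~\cite{Asa70} and Suzuki--Fisher~\cite{SF71} on quantum spins, see Dunlop--Newman~\cite{DN75} and Dunlop~\cite{Dun79}. Lieb and Sokal~\cite{LS81} gave a general method, in which the interaction acts as a differential operator on the Laplace transforms of the single spins. For large $N$ their method needs a strongly anisotropic interaction. The isotropic case $N \ge 4$ has remained an open problem, see Fr\"ohlich--Rodriguez~\cite{FR12}. Recently Kozitsky~\cite{Koz26} treated one-dimensional chains with $N$ even.

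\subsection{Results}
We prove Fisk's conjecture for all $r$, in a stronger form (Theorem~\ref{Theorem: Fisk}). The zeros remain negative even after the $k$-th coefficient of~\eqref{eq: Fisk} is multiplied by
\begin{equation}\label{eq: weights}
    \omega_{r,k} = (2)_k (3)_k \dotsm (r)_k, \qquad (u)_k = u (u+1) \dotsm (u+k-1).
\end{equation}
The result extends to entire functions (Corollary~\ref{Corollary: entire}).

The algebraic step is an expansion of $s_{(r^k)}$ as a sum over $r$ arbitrary $k$-subsets, in which only neighbouring subsets interact (Proposition~\ref{Proposition: columns}). It leads to a variation of $s_{(r^k)}$ depending on $rn$ variables, and we prove real-rootedness in this generality (Theorem~\ref{Theorem: variation}).

The analytic step is Theorem~\ref{Theorem: wave}. It says that the operator
\[
    \exp \Bigl( - \tfrac{1}{2} \bigl( \partial_e^2 - \partial_{v_1}^2 - \dotsb - \partial_{v_m}^2 \bigr) \Bigr)
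\]
preserves real polynomials without zeros in the tube over a convex cone, provided the cone contains the light cone of the wave operator. The number $m$ of space directions is arbitrary. The case $m = 0$ is the classical backward heat flow, see de Bruijn~\cite{dB50} and Lieb--Sokal~\cite{LS81}.

Theorem~\ref{Theorem: wave} also implies that the zeros of~\eqref{eq: ON} are purely imaginary for all $N$ (Theorem~\ref{Theorem: Lee-Yang} and Corollary~\ref{Corollary: imaginary}). We allow $|\varphi|^4$ spins, fields depending on the site, and couplings whose transverse part is bounded by the longitudinal part. This application uses only Section~\ref{Section: wave} and does not involve symmetric functions.

\section{Rectangular Schur functions}\label{Section: Schur}

In this section we sum the determinants~\eqref{eq: NK} into an average over $\SU(r)$, and then compute the average one column at a time.

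We write $[n] = \{1, \dotsc, n\}$, and $x^I = \prod_{i \in I} x_i$ for $I \subset [n]$. All group integrals are taken against the Haar probability measure.

\subsection{A Littlewood-type identity}

\begin{proposition}\label{Proposition: Littlewood}
    We have
    \[
        \sum_{k=0}^n s_{(r^k)}(x_1, \dotsc, x_n) = \int_{\SU(r)} \prod_{i=1}^n \det(1 + x_i g) \, dg .
    \]
\end{proposition}

\begin{proof}
    By the dual Cauchy identity (\cite[Chapter~I.4]{Mac95}, see also~\cite[Proposition~2.5]{Gol21}), the integrand equals $\sum_{\lambda \subset (r^n)} s_\lambda(x) s_{\lambda'}(g)$. The character $s_{\lambda'}$ of $\SU(r)$ is irreducible, and it is trivial exactly when $\lambda' = (k^r)$ for some $k$.
\end{proof}

\subsection{Expansion in columns}

Given $u \ge 1$ and $I, J \subset [n]$, put
\[
    m_u(I, J) =
    \begin{cases}
        \delta! / (u)_\delta, \ \text{where } \delta = |I \setminus J|, & \text{if } |I| = |J|, \\
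        0 & \text{otherwise}.
    \end{cases}
\]
These numbers are moments of a sphere. Let $\eta \in \C^u = \R^{2u}$ have independent real Gaussian coordinates of mean $0$ and variance $1/2$. Write one of its complex coordinates as $\xi = |\eta| \alpha$. Then $\alpha$ is a coordinate of a uniform unit vector in $\C^u$ and is independent of $|\eta|$. From $\E\, \xi^a \overline{\xi}^{\,b} = \delta_{ab} \, a!$ and $\E |\eta|^{2k} = (u)_k$ we get
\begin{equation}\label{eq: moments}
    \E \, \alpha^{|I \setminus J|} \, \overline{\alpha}^{\,|J \setminus I|} = m_u(I, J).
\end{equation}

\begin{proposition}\label{Proposition: columns}
    The following identity holds, where $I_1, \dotsc, I_r$ range independently over the $k$-subsets of $[n]$:
    \begin{equation}\label{eq: columns}
        s_{(r^k)}(x_1, \dotsc, x_n) = \sum_{I_1, \dotsc, I_r} x^{I_1} \dotsm x^{I_r} \prod_{u=2}^r m_u(I_u, I_{u-1}).
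    \end{equation}
\end{proposition}

\begin{proof}
    Let $\SU(r)$ act diagonally on $\mathcal{E}_r = (\bigwedge \C^r)^{\otimes n}$. The standard basis vectors $e_{S_1} \otimes \dotsb \otimes e_{S_n}$ are indexed by subsets $S_i \subset [r]$. We record such a vector by the sets $I_u = \{ i : u \in S_i \}$, $u \in [r]$. Introduce three operators on $\mathcal{E}_r$:
    \begin{enumerate}
        \item $X_r$ multiplies a basis vector by $\prod_i x_i^{|S_i|} = x^{I_1} \dotsm x^{I_r}$;
        \item $P_r = \int_{\SU(r)} g \, dg$ is the projection onto the invariants;
        \item $\Pi_{r,I}$ is the projection onto the basis vectors with $I_r = I$.
    \end{enumerate}
    Put $\psi_r(I) = \Tr (X_r P_r \Pi_{r,I})$. Since $\Tr(X_r g) = \prod_i \det(1 + x_i g)$, Proposition~\ref{Proposition: Littlewood} gives $\sum_I \psi_r(I) = \sum_k s_{(r^k)}(x)$. Clearly $\psi_1(I) = x^I$. We claim that for $r \ge 2$
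    \begin{equation}\label{eq: recursion}
        \psi_r(I) = x^I \sum_J m_r(I, J) \, \psi_{r-1}(J).
    \end{equation}
    Iterating~\eqref{eq: recursion} and taking the terms of degree $rk$ yields~\eqref{eq: columns}.

    To prove the claim, we use the standard recursive description of the Haar measure, cf.~\cite{DS87}. Let $\alpha$ be a coordinate of a uniform unit vector in $\C^r$. Let $\beta$ have modulus $\sqrt{1 - |\alpha|^2}$ and an independent uniform argument. Define $\gamma \in \SU(r)$ by
    \[
        \gamma e_{r-1} = \overline{\alpha} e_{r-1} - \overline{\beta} e_r, \qquad
        \gamma e_r = \beta e_{r-1} + \alpha e_r, \qquad
        \gamma e_u = e_u \quad (u \le r - 2).
    \]
    If $g', g''$ are independent Haar elements of $\SU(r-1)$, then $g' \gamma g''$ is a Haar element of $\SU(r)$. Indeed, its last column is uniform on the sphere, and its law is right invariant under $\SU(r-1)$.

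    Hence $P_r = \E \, P' \gamma P'$, where $P'$ is the average of $\SU(r-1)$ acting on $\mathcal{E}_r$. The operators $P'$, $X_r$, $\Pi_{r,I}$ commute with each other, so
    \[
        \psi_r(I) = \E \Tr \bigl( X_r P' \cdot \Pi_{r,I} \gamma \Pi_{r,I} \bigr).
    \]
    Identify the image of $\Pi_{r,I}$ with $\mathcal{E}_{r-1}$ by forgetting $I_r$. Then $X_r P'$ becomes $x^I X_{r-1} P_{r-1}$.

    The element $\gamma$ preserves $I_1, \dotsc, I_{r-2}$ and all the numbers $|S_i \cap \{r-1, r\}|$. Therefore $\Pi_{r,I} \gamma \Pi_{r,I}$ is diagonal. The $i$-th tensor factor contributes $\alpha$ if $S_i$ contains $r$ but not $r-1$, contributes $\overline{\alpha}$ if $S_i$ contains $r-1$ but not $r$, and contributes $1$ otherwise. That is,
    \[
        \Pi_{r,I} \gamma \Pi_{r,I} = \sum_J \alpha^{|I \setminus J|} \, \overline{\alpha}^{\,|J \setminus I|} \, \Pi_{r-1,J}.
    \]
    Now~\eqref{eq: recursion} follows from~\eqref{eq: moments}.
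\end{proof}

\begin{example}
    For $r = 2$ the weight is $1/(\delta + 1)$. Thus a monomial of $s_{(2^k)}$ in which exactly $2\delta$ variables have exponent one has the Catalan number $\binom{2\delta}{\delta} / (\delta + 1)$ as its coefficient. This is the expansion behind Br\"and\'en's proof in~\cite{Bra11}.
\end{example}

\subsection{A variation}

Formula~\eqref{eq: columns} shows how to split the powers $x_i^r$.

\begin{definition}
    Let $y = (y_1, \dotsc, y_r)$ consist of $r$ sequences of variables $y_u = (y_{u1}, \dotsc, y_{un})$. We set
    \[
        S_k(y) = \sum_{|I_1| = \dotsb = |I_r| = k} y_1^{I_1} \dotsm y_r^{I_r} \prod_{u=2}^r m_u(I_u, I_{u-1}).
    \]
\end{definition}

The polynomial $S_k(y)$ is affine in each variable, and it equals $s_{(r^k)}(x)$ when all $y_{ui} = x_i$. For $n = k = 1$ and $y_{u1} = x - c_{u-1}$ it is the factorial power. In general it is not symmetric, so it differs from the variations studied in~\cite{Gol21}.

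\section{The wave operator}\label{Section: wave}

In this section we prove that the exponential of a wave operator preserves stability.

\subsection{Stable and hyperbolic polynomials}

Let $V$ be a finite-dimensional real vector space, and let $K \subset V$ be a nonempty open convex cone.

\begin{definition}
    A polynomial on $V$ is \emph{$K$-stable} if it has no zeros in the tube $V + \ii K$. For $V = \R^n$ and $K = \R_{>0}^n$ we just say \emph{stable}.

    A real homogeneous polynomial $P$ is \emph{hyperbolic} with respect to a vector $e$ if $P(e) \ne 0$ and $t \mapsto P(w + te)$ has only real zeros for each real $w$. It is \emph{strictly hyperbolic} if these zeros are simple whenever $w \notin \R e$.
\end{definition}

We need three classical facts.
\begin{enumerate}
    \item (Hurwitz.) On a connected open set, a locally uniform limit of holomorphic functions without zeros either has no zeros or vanishes identically.
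    \item (G\aa rding~\cite{Gar59}.) Let $P$ be hyperbolic with respect to $e$, and let $\Gamma(P)$ be the connected component of $e$ in the real set $\{ P \ne 0 \}$. Then $\Gamma(P)$ is an open convex cone, and $P$ is $\Gamma(P)$-stable.
    \item (Nuij~\cite{Nui68}.) Among forms of a given degree, those strictly hyperbolic with respect to $e$ form an open set. Every form hyperbolic with respect to $e$ is a limit of them.
\end{enumerate}

Given vectors $e, v_1, \dotsc, v_m$, we write
\[
    Q = \partial_e^2 - \sum_{j=1}^m \partial_{v_j}^2, \qquad
    \mathcal{B} = \Bigl\{ e + \sum_{j=1}^m b_j v_j \ : \ \sum_{j=1}^m b_j^2 \le 1 \Bigr\}.
\]
If $\eta_0, \dotsc, \eta_m$ are independent standard real Gaussian variables, then for any polynomial $f$
\begin{equation}\label{eq: Gaussian}
    \exp(-Q/2) f (x) = \E \, f \Bigl( x + \ii \eta_0 e + \sum_{j=1}^m \eta_j v_j \Bigr).
\end{equation}

\subsection{Double zeros}

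The following lemma explains why one time direction can balance any number of space directions. Its first step is the localisation argument of Atiyah--Bott--G\aa rding~\cite{ABG70}.

\begin{lemma}\label{Lemma: double zero}
    Let $\Gamma$ be an open convex cone containing $\mathcal{B}$, and let $G$ be a real $\Gamma$-stable polynomial. Suppose that at a real point $w_0$ we have $G(w_0) = \partial_e G(w_0) = 0$ and $\partial_e^2 G(w_0) > 0$. Then $QG(w_0) \ge 0$.
\end{lemma}

\begin{proof}
    Let $H(w)$ be the lowest nonzero homogeneous component of $G(w_0 + w)$, and let $d \le 2$ be its degree. Since $H(w) = \lim_{\lambda \to 0+} \lambda^{-d} G(w_0 + \lambda w)$, Hurwitz's theorem shows that $H$ is $\Gamma$-stable. In particular $H(e) \ne 0$, which forces $d = 2$. Thus $H(w) = \frac{1}{2} \partial_w^2 G(w_0)$, and $H > 0$ on $\Gamma$.

    Denote by $H(w, w')$ the associated bilinear form. For $w' \in \Gamma$ and real $w$ the polynomial $t \mapsto H(w + tw')$ has real zeros, so
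    \[
        H(w, w')^2 \ge H(w) H(w').
    \]
    This has two consequences. First, $H \le 0$ on the hyperplane $H(\cdot, e) = 0$. Hence the matrix $M = [H(v_j, v_l)]_{j,l=1}^m$ has at most one positive eigenvalue. Second, $H(w, w')$ does not vanish on the connected set $\Gamma \times \Gamma$, so it is positive there.

    If $M$ has no positive eigenvalue, then $\Tr M \le 0 < H(e)$. Otherwise take a unit eigenvector $b$ for the positive eigenvalue and put $v = \sum_j b_j v_j$. Then $\Tr M \le H(v)$. Since $e \pm v \in \Gamma$, we also have
    \[
        H(e) - H(v) = H(e + v, e - v) > 0.
    \]
    In both cases $QG(w_0) = 2 (H(e) - \Tr M) \ge 0$.
\end{proof}

\subsection{Preservation of stability}

\begin{theorem}\label{Theorem: wave}
    Assume that $\mathcal{B}$ lies in the closure of $K$. If $f$ is a real $K$-stable polynomial, then so is $\exp(-Q/2) f$.
\end{theorem}

\begin{proof}
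    Let $D$ be the degree of $f$, and let $f_D$ be its top homogeneous component. We may assume that $D \ge 2$.

    \emph{Step 1: homogenisation.}
    The polynomial $\exp(-Q/2) f$ has top component $f_D$, so it is not zero. By Hurwitz's theorem it suffices to prove the statement with $e$ replaced by $e + \lambda e'$, where $e' \in K$ and $\lambda > 0$ is small. Hence we may assume that $\mathcal{B} \subset K$.

    The form $f_D(x) = \lim_{\lambda \to +\infty} \lambda^{-D} f(\lambda x)$ is $K$-stable. In particular, it has no zeros in $K$. Put $W = V \oplus \R$, denote the new coordinate by $\theta$, and regard $V$ as the hyperplane $\theta = 0$. Consider the form
    \[
        P(x, \theta) = \theta^D f(x / \theta).
    \]
    Since $f$ and $f_D$ are real, they have no zeros in $V \pm \ii K$. Therefore $P$ is hyperbolic with respect to $e$. For $0 \le s \le 1/2$ put $P_s = \exp(-s \theta^2 Q) P$. Then
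    \begin{equation}\label{eq: restrictions}
        P_s(x, 0) = f_D(x), \qquad P_{1/2}(x, 1) = \exp(-Q/2) f(x).
    \end{equation}

    \emph{Step 2: perturbation.}
    Let $\rho$ be the pullback to $W$ of a positive definite quadratic form on $W / \R e$. For $\varepsilon > 0$ consider the operator
    \[
        L_\varepsilon = - \theta^2 Q - \varepsilon \rho \, \partial_e^2 .
    \]
    It preserves the degree of a form. It commutes with $\partial_e$, because $\partial_e \theta = \partial_e \rho = 0$.

    By Nuij's theorem, choose strictly hyperbolic forms $P^\varepsilon$ tending to $P$ as $\varepsilon \to 0$. Put $P_s^\varepsilon = \exp(s L_\varepsilon) P^\varepsilon$. Then $P_s^\varepsilon \to P_s$ uniformly in $s \in [0, 1/2]$. By~\eqref{eq: restrictions}, $P_s$ has no zeros in the compact set $\mathcal{B}$. Fix $\varepsilon$ so small that the same is true of $P_s^\varepsilon$ for all $s \in [0, 1/2]$.

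    \emph{Step 3: the zeros never collide.}
    We claim that $P_s^\varepsilon$ is strictly hyperbolic for all $s \in [0, 1/2]$. Suppose not. As strict hyperbolicity is an open condition, there is a first time $s_0 > 0$ at which it fails.

    The form $R = P_{s_0}^\varepsilon$ is still hyperbolic, since it is a limit of hyperbolic forms and $R(e) \ne 0$. The set $\mathcal{B}$ is connected and contains $e$, so $\mathcal{B} \subset \Gamma(R)$. There is a real point $w_0 \notin \R e$ such that $t \mapsto R(w_0 + te)$ has a zero of some order $\mu \ge 2$ at $t = 0$. Put
    \[
        G_s = \pm \partial_e^{\mu - 2} P_s^\varepsilon, \qquad g_s(t) = G_s(w_0 + te),
    \]
    with the sign chosen so that $g_{s_0}''(0) > 0$. Then $g_{s_0}(0) = g_{s_0}'(0) = 0$, and $\partial_s G_s = L_\varepsilon G_s$. By Rolle's theorem, $g_s$ has only real zeros for $s \le s_0$.

    For $w \in W + \ii \Gamma(R)$, all zeros of $t \mapsto R(w + te)$ lie in the open lower half-plane, by G\aa rding's theorem. So $G_{s_0}$ is $\Gamma(R)$-stable by the Gauss--Lucas theorem. Lemma~\ref{Lemma: double zero} and the inequality $\rho(w_0) > 0$ now give
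    \[
        \partial_s g_s(0) \big|_{s = s_0} = - \theta(w_0)^2 \, Q G_{s_0}(w_0) - \varepsilon \rho(w_0) \, g_{s_0}''(0) < 0 .
    \]
    Hence there is $\lambda > 0$ such that, for all $s < s_0$ close to $s_0$,
    \[
        g_s(t) > g_{s_0}(t) \ge 0 \qquad \text{for } -\lambda \le t \le \lambda .
    \]
    On the other hand, by continuity of zeros, $g_s$ has two zeros in the disc $|t| < \lambda$ for such $s$, and they are real. This contradiction proves the claim.

    \emph{Step 4: conclusion.}
    Letting $\varepsilon \to 0$, we see that $P_{1/2}$ is hyperbolic with respect to $e$. By~\eqref{eq: restrictions} it has no zeros in the connected set $K$, which contains $e$. So $K \subset \Gamma(P_{1/2})$. By G\aa rding's theorem, $P_{1/2}(x, 1) \ne 0$ for $x \in V + \ii K$, as required.
\end{proof}

\begin{example}
    Take $f = \prod_l (z_l + t + c_l \cdot y)$, where $y \in \R^m$ and $c_l \in \R^m$, $|c_l| \le 1$. Let $Q = \partial_t^2 - \Delta_y$. At $t = 0$, $y = 0$, formula~\eqref{eq: Gaussian} gives the matching polynomial in the variables $z_l$ with edge weights $1 - c_l \cdot c_{l'} \ge 0$. Its stability is an instance of the Heilmann--Lieb theorem~\cite{HL72}.
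\end{example}

\subsection{The Lorentz cone}

For $w = (w_0, \dotsc, w_{d-1}) \in \C^d$ put
\[
    q(w) = w_0^2 - w_1^2 - \dotsb - w_{d-1}^2,
\]
and let $C_d = \{ w \in \R^d : w_0 > 0, \ q(w) > 0 \}$ be the Lorentz cone. For $d \ge 2$ we write $w_\pm = w_0 \pm w_1$.

\begin{lemma}\label{Lemma: Lorentz}
    Let $w \in \R^d + \ii C_d$. Then $q(w) \notin [0, +\infty)$. If $d \ge 2$, then also $\Im w_+ > 0$ and $\Im \bigl( q(w) / w_+ \bigr) > 0$.
\end{lemma}

\begin{proof}
    If $q(w)$ is real, then $\Re w$ is $q$-orthogonal to $\Im w \in C_d$. Hence $q(\Re w) \le 0$, and $q(w) = q(\Re w) - q(\Im w) < 0$.

    The inequality $\Im w_+ > 0$ is clear. Put $b = q(w) / w_+$ and $w' = w - \frac{b}{2} (1, -1, 0, \dotsc, 0)$. Then $q(w') = q(w) - b w_+ = 0$. If $\Im b \le 0$, then $w'$ lies in the tube, contrary to the first statement.
\end{proof}

\section{Fisk's conjecture}

In this section we show that each step of the expansion~\eqref{eq: columns} preserves stability.

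\subsection{Transfer operators}

For $u \ge 2$ define an operator on multi-affine polynomials in $z_1, \dotsc, z_n$ by
\[
    T_u z^J = (u)_{|J|} \sum_{I \subset [n]} m_u(I, J) \, z^I .
\]

\begin{proposition}\label{Proposition: transfer}
    If $f$ is a real stable multi-affine polynomial, then $T_u f$ is stable or zero.
\end{proposition}

\begin{proof}
    Write $f = \sum_J f_J z^J$. For $w \in \C^{2u}$ and $\zeta \in \C^n$ consider the real polynomial
    \begin{align*}
        F(w, \zeta)
        &= \prod_{i=1}^n (w_+ + \zeta_i) \cdot f \left( \frac{q(w) + \zeta_1 w_-}{w_+ + \zeta_1}, \dotsc, \frac{q(w) + \zeta_n w_-}{w_+ + \zeta_n} \right) \\
        &= \sum_J f_J \prod_{i \in J} \bigl( q(w) + \zeta_i w_- \bigr) \prod_{i \notin J} (w_+ + \zeta_i).
    \end{align*}
    The $i$-th argument of $f$ is $q(w') / w'_+$, where $w' = w + \frac{\zeta_i}{2} (1, 1, 0, \dotsc, 0)$. By Lemma~\ref{Lemma: Lorentz}, $F$ is $K$-stable for $K = C_{2u} \times \R_{>0}^n$.

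    Apply Theorem~\ref{Theorem: wave}, taking for $e, v_1, \dotsc, v_{2u-1}$ the coordinate vectors of $\R^{2u}$ divided by $\sqrt{2}$. Then let $w \to 0$ inside the tube. By~\eqref{eq: Gaussian} and Hurwitz's theorem, the polynomial
    \[
        \widetilde{F}(\zeta) = \E \, F \bigl( (\ii \eta_0, \eta_1, \dotsc, \eta_{2u-1}), \zeta \bigr)
    \]
    is stable or zero. Here the $\eta_j$ are independent centred Gaussian variables of variance $1/2$.

    At the point $w = (\ii \eta_0, \eta_1, \dotsc, \eta_{2u-1})$ we have
    \[
        q(w) = -|\eta|^2, \qquad w_+ = \xi, \qquad w_- = - \overline{\xi}, \qquad \text{where } \xi = \eta_1 + \ii \eta_0 .
    \]
    Thus the coefficient of $f_J \, \zeta^{[n] \setminus I}$ in $\widetilde{F}$ is
    \[
        (-1)^{|J|} \, \E \, |\eta|^{2 |I \cap J|} \, \xi^{|I \setminus J|} \, \overline{\xi}^{\,|J \setminus I|} = (-1)^{|J|} (u)_{|J|} \, m_u(I, J),
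    \]
    where we substituted $\xi = |\eta| \alpha$ and used~\eqref{eq: moments}. In other words,
    \[
        \widetilde{F}(\zeta) = \zeta_1 \dotsm \zeta_n \cdot (T_u f)(-1/\zeta_1, \dotsc, -1/\zeta_n).
    \]
    The map $\zeta \mapsto -1/\zeta$ is a bijection of the upper half-plane, and the proposition follows.
\end{proof}

\subsection{Real zeros}

Recall the weights $\omega_{r,k}$ from~\eqref{eq: weights}.

\begin{theorem}\label{Theorem: variation}
    If all $y_{ui}$ are positive, then $\sum_{k=0}^n \omega_{r,k} S_k(y) \, t^k$ has only negative zeros.
\end{theorem}

\begin{proof}
    Define multi-affine polynomials by
    \[
        \Phi_1(z) = \prod_{i=1}^n (1 + y_{1i} z_i), \qquad
        \Phi_u(z) = (T_u \Phi_{u-1})(y_{u1} z_1, \dotsc, y_{un} z_n).
    \]
    They have nonnegative coefficients and constant term $1$. By Proposition~\ref{Proposition: transfer} and induction, they are stable. The polynomial in the statement is $\Phi_r(t, \dotsc, t)$. It has nonnegative coefficients, constant term $1$, and no zeros in the upper half-plane. So its zeros are negative.
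\end{proof}

\begin{theorem}\label{Theorem: Fisk}
    Let $p(t) = \sum_{k=0}^n a_k t^k$ be a real polynomial with only negative zeros, and let $r \ge 1$. Then both polynomials
    \[
        \sum_{k=0}^n \omega_{r,k} \det \left[ a_{k-i+j} \right]_{i,j=1}^r t^k
        \qquad \text{and} \qquad
        \sum_{k=0}^n \det \left[ a_{k-i+j} \right]_{i,j=1}^r t^k
    \]
    have only negative zeros.
\end{theorem}

\begin{proof}
    We may assume that $p(t) = \prod_i (1 + x_i t)$ with $x_i > 0$. By~\eqref{eq: NK} and Proposition~\ref{Proposition: columns}, the first statement is Theorem~\ref{Theorem: variation} with $y_{ui} = x_i$.

    By a theorem of Laguerre (see~\cite[Chapter~VIII]{Lev80}), if $\sum_k b_k t^k$ has only negative zeros and $u > 0$, then so does $\sum_k b_k t^k / (u)_k$. Applying this for $u = 2, \dotsc, r$ removes the weights.
\end{proof}

\begin{corollary}\label{Corollary: entire}
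    Consider the class of entire functions $\exp(ct) \prod_i (1 + x_i t)$, where $c, x_i \ge 0$ and $\sum_i x_i < \infty$. Both transformations of Theorem~\ref{Theorem: Fisk} map this class to itself.
\end{corollary}

\begin{proof}
    By the Laguerre--P\'olya theorem~\cite[Chapter~VIII]{Lev80}, the class consists of the locally uniform limits of polynomials with negative zeros and constant term $1$. Take such a convergent sequence of polynomials. The transformed polynomials converge coefficientwise. Each has the form $\prod_j (1 + x'_j t)$ with $x'_j > 0$, where $\sum_j x'_j$ is the coefficient of $t$ and so stays bounded. Hence they are bounded by $\exp(\mathrm{const} \cdot |t|)$ and converge locally uniformly.
\end{proof}

\begin{remark}
    The product of the hook lengths of $(r^k)$ is $k! \, \omega_{r,k}$. Therefore the weighted transformation fixes the function $\exp(t)$.
\end{remark}

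\section{The Lee--Yang theorem}

In this section we apply Theorem~\ref{Theorem: wave} to ferromagnets with $N$-component spins.

We split vectors of $\C^N$ as $h = (h^0, h^\perp) \in \C \times \C^{N-1}$. The dot product is bilinear, and $\| \cdot \|$ is the Hermitian norm.

\subsection{One spin}

\begin{definition}
    A \emph{spin measure} on $\R^N$ is a positive multiple of one of the following:
    \begin{enumerate}
        \item the uniform measure on a sphere centred at the origin;
        \item the measure $\exp(-a \|\sigma\|^4 - b \|\sigma\|^2) \, d\sigma$, where $a > 0$ and $b \in \R$.
    \end{enumerate}
\end{definition}

Multiplying a spin measure by $\exp(-\kappa \|\sigma\|^2)$, $\kappa \in \R$, gives a spin measure. The next lemma is known, see~\cite{LS81} and~\cite{KW01}. We include a short proof.

\begin{lemma}\label{Lemma: one spin}
    The Laplace transform $F(h) = \int \exp(h \cdot \sigma) \, d\nu(\sigma)$ of a spin measure has the form
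    \[
        F(h) = F(0) \prod_{l} (1 + \beta_l \, h \cdot h), \qquad \beta_l > 0, \quad \sum_l \beta_l < \infty .
    \]
    All partial products are bounded in modulus by $c \exp(c \|h\|^{4/3})$, for some constant $c$.
\end{lemma}

\begin{proof}
    By rotation invariance, $F(h) = \phi(h \cdot h)$, where $\phi$ is entire with positive Taylor coefficients. For $x \ge 0$ we have $\phi(x) \le c \exp(c x^{2/3})$. By Hadamard's factorisation theorem, it suffices to show that all zeros of $\phi$ are real. The bound then follows from $|h \cdot h| \le \|h\|^2$.

    For the unit sphere, $\phi(-t^2)$ is proportional to $t^{1 - N/2} J_{N/2 - 1}(t)$. This Bessel function has only real zeros~\cite[Section~15.25]{Wat44}.

    In the quartic case, the Laplacian in $h$ acts on functions of $x = h \cdot h$ as $\mathcal{D} = 4x \partial_x^2 + 2N \partial_x$. Consider functions $\chi(x) = \exp(\lambda x) p(x)$, where $\lambda > 0$ and $p$ is a polynomial with positive coefficients and real zeros. The derivative $\chi'$ has the same form. For $\vartheta = \arg x \in (0, \pi)$, partial fractions give
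    \[
        \arg \frac{\chi'}{\chi} \in (-\vartheta, 0], \qquad
        \arg \frac{\mathcal{D} \chi}{\chi'} = \arg \Bigl( 2N + 4x \frac{\chi''}{\chi'} \Bigr) \in [0, \vartheta].
    \]
    So $\mathcal{D} \chi / \chi$ is not a negative number. Hence $(1 + \varepsilon \mathcal{D}) \chi$ has the same form as $\chi$ for every $\varepsilon > 0$.

    Put $\tau = \|\sigma\|^2$ and $\varepsilon = \sqrt{2a / M}$ for a large integer $M$. The density
    \[
        (1 + \varepsilon \tau)^M \exp \bigl( -(M \varepsilon + b) \tau \bigr)
    \]
    has Laplace transform proportional to $(1 + \varepsilon \mathcal{D})^M \exp(\lambda x)$, where $\lambda = 1 / (4 M \varepsilon + 4b)$. This transform has only real zeros in $x$. As $M \to \infty$, the density tends to $\exp(-a \tau^2 - b \tau)$. It is bounded by $\exp \bigl( -a \tau^2 / (1 + \varepsilon_0 \tau) - b \tau \bigr)$ for any fixed $\varepsilon_0 \ge \varepsilon$, and we take $\varepsilon_0$ so small that $a / \varepsilon_0 + b > 0$. Dominated convergence and Hurwitz's theorem finish the proof.
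\end{proof}

\subsection{Interacting spins}

\begin{theorem}\label{Theorem: Lee-Yang}
    Let $N \ge 1$, and let $\nu_1, \dotsc, \nu_n$ be spin measures on $\R^N$. For each pair $i < j$, let $J_{ij} \ge 0$, and let $A_{ij}$ be a real $(N-1) \times (N-1)$ matrix of operator norm at most $1$. Then the partition function
    \[
        Z(h_1, \dotsc, h_n) = \int \exp \Bigl( \sum_{i<j} J_{ij} \bigl( \sigma_i^0 \sigma_j^0 + \sigma_i^\perp \cdot A_{ij} \sigma_j^\perp \bigr) + \sum_{i} h_i \cdot \sigma_i \Bigr) \prod_{i} d\nu_i(\sigma_i)
    \]
    does not vanish whenever $\Re h_i^0 > \| \Im h_i^\perp \|$ for all $i$.
\end{theorem}

\begin{proof}
    We first write the interaction as a Gaussian average. Fix a pair $i < j$, and abbreviate $J = J_{ij}$, $A = A_{ij}$. Consider the $(N-1) \times (2N-2)$ matrices
    \[
        U = \bigl( 1, \ 0 \bigr), \qquad U' = \bigl( A^t, \ (1 - A^t A)^{1/2} \bigr).
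    \]
    They satisfy $U U^t = U' (U')^t = 1$ and $U (U')^t = A$. Let $(\eta_0, \eta) \in \R \times \R^{2N-2}$ be a standard Gaussian vector. Attach to the sites $i$ and $j$ the random fields
    \begin{equation}\label{eq: fields}
        \sqrt{J} \, (\eta_0, U \eta) \qquad \text{and} \qquad \sqrt{J} \, (\eta_0, U' \eta).
    \end{equation}
    The expected exponential of the sum of their products with $\sigma_i$ and $\sigma_j$ equals
    \[
        \exp \Bigl( J \bigl( \sigma_i^0 \sigma_j^0 + \sigma_i^\perp \cdot A \sigma_j^\perp \bigr) + \frac{J}{2} \bigl( \|\sigma_i\|^2 + \|\sigma_j\|^2 \bigr) \Bigr).
    \]
    Do this independently for all pairs. Let $\varphi_i$ be the total random field at the site $i$, and let $\kappa_i$ be the sum of the couplings $J$ over the pairs containing $i$. By Fubini's theorem,
    \begin{equation}\label{eq: HS}
        Z(h_1, \dotsc, h_n) = \E \prod_{i=1}^n F_i(h_i + \varphi_i),
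    \end{equation}
    where $F_i$ is the Laplace transform of the spin measure $\exp(-\kappa_i \|\sigma\|^2 / 2) \, d\nu_i(\sigma)$.

    Now substitute $w_i = (\ii h_i^0, h_i^\perp)$. Then $h_i \cdot h_i = -q(w_i)$, and the domain in the statement becomes the tube over $K = (C_N)^n$. Replace each $F_i$ by its $L$-th partial product from Lemma~\ref{Lemma: one spin}. Up to a positive constant, we obtain the real polynomial
    \[
        f_L(w) = \prod_{i=1}^n \prod_{l \le L} \bigl( 1 - \beta_{il} \, q(w_i) \bigr),
    \]
    which is $K$-stable by Lemma~\ref{Lemma: Lorentz}.

    In the variables $w$, averaging over the fields~\eqref{eq: fields} of one pair is an operation of the form~\eqref{eq: Gaussian}. For $\|b\| \le 1$, the corresponding vector $e + \sum_l b_l v_l$ has the components $\sqrt{J} (1, U b)$ and $\sqrt{J} (1, U' b)$ at the sites $i$ and $j$, and zero elsewhere. As $U$ and $U'$ have norm at most $1$, this vector lies in the closure of $K$. Applying Theorem~\ref{Theorem: wave} once for each pair, we see that the full average of $f_L$ is $K$-stable.

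    Let $L \to \infty$. By the bound in Lemma~\ref{Lemma: one spin} and dominated convergence, these averages converge locally uniformly to a positive multiple of~\eqref{eq: HS}. The limit is not identically zero, since $Z > 0$ for real fields. Hurwitz's theorem gives the result.
\end{proof}

\begin{corollary}\label{Corollary: imaginary}
    For every $N \ge 1$ and all $J_{ij} \ge 0$, the zeros of the partition function~\eqref{eq: ON} are purely imaginary. The same holds for $|\varphi|^4$ spins.
\end{corollary}

\begin{proof}
    By rotation invariance we may take $\mathbf{e} = (1, 0, \dotsc, 0)$. Theorem~\ref{Theorem: Lee-Yang} with $A_{ij} = 1$ and $h_i = h \mathbf{e}$ excludes zeros with $\Re h > 0$. The partition function is even in $h$.
\end{proof}

\begin{remark}
    The terms $\|\sigma_i\|^2 + \|\sigma_j\|^2$ added to each interaction are essential to the argument. They complete the interaction to a wave operator in the diagonal direction.

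    The interaction alone corresponds to $\exp(-J \langle \partial_w, \partial_{w'} \rangle)$, where $\langle \cdot, \cdot \rangle$ is the Lorentz product. This operator sends the stable polynomial $q(w) q(w')$ to
    \[
        q(w) q(w') - 4J \langle w, w' \rangle + 2N J^2 .
    \]
    At $w = w' = (x, 0, \dotsc, 0)$ the result equals $(x^2 - 2J)^2 + (2N - 4) J^2$. For $J > 0$ and $N \ge 3$ it has zeros with $\Im x > 0$, so this operator does not preserve stability.
\end{remark}

\end{document}
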